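# GROUPS OF POLYNOMIAL GROWTH OF DEGREE $D$ EMBED COARSELY IN $\mathbb R^{D+1}$

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous montrons qu'un groupe de type fini à croissance polynomiale de degré $D$ se plonge grossièrement dans $\mathbb R^{D+1}$, et que cette dimension est optimale si le groupe n'est pas virtuellement abélien. La même construction plonge le groupe de Heisenberg quasisymétriquement dans $\mathbb R^5$, et le plan hyperbolique complexe quasi-isométriquement dans l'espace hyperbolique réel de dimension $6$.

**Abstract.** We show that a finitely generated group of polynomial growth of degree $D$ embeds coarsely in $\mathbb R^{D+1}$, and that this dimension is optimal unless the group is virtually abelian. The same construction gives the least dimension for quasisymmetric embeddings of Carnot groups. In particular the Heisenberg group embeds quasisymmetrically in $\mathbb R^5$, and the complex hyperbolic plane embeds quasi-isometrically in real hyperbolic $6$-space.

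&nbsp;

Our aim is to find the smallest Euclidean space that contains a coarse copy of a given group of polynomial growth. Assouad's embedding theorem [A] shows that some Euclidean space does, and a count of points shows that its dimension is at least the degree of growth. We prove that one more dimension is always enough.

A finitely generated group $\Gamma$, with a word distance $d$, has polynomial growth of degree $D$ when its balls of radius $r\ge1$ have cardinality comparable to $r^D$. A map $f:\Gamma\to\mathbb R^N$ is a coarse embedding when it is Lipschitz and $|f(p)-f(q)|$ tends to $+\infty$ with $d(p,q)$. For quasisymmetric maps we refer to [H].

**Remark 1.** By the theorems of Gromov [Gr] and Malcev, such a group $\Gamma$ has a subgroup of finite index which is a cocompact lattice in a simply connected nilpotent Lie group $G$. The group $G$ is abelian exactly when $\Gamma$ is virtually abelian. Let $\mathfrak g_1=\mathfrak g$, $\mathfrak g_{s+1}=[\mathfrak g,\mathfrak g_s]$ be the lower central series of its Lie algebra. Choose a basis $X_1,\dots,X_n$ of $\mathfrak g$ and integers $s_i\geq 1$ such that each $\mathfrak g_s$ is spanned by the $X_i$ with $s_i\ge s$, and set $\|\exp\sum t_iX_i\|=\max_i|t_i|^{1/s_i}$. Guivarc'h [Gu] proved that every left-invariant Riemannian distance $d$ on $G$ satisfies
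$$
C^{-1}(1+\|p^{-1}q\|)\le 1+d(p,q)\le C(1+\|p^{-1}q\|), \tag{2}
$$
and that the degree of growth is $D=\sum_i s_i$. Note that $D\ge n+1$ when $G$ is not abelian.

Here is our main result.

**Theorem 3.** *Let $\Gamma$ be a finitely generated group of polynomial growth of degree $D$. The least $N$ such that $\Gamma$ embeds coarsely in $\mathbb R^N$ is $D$ if $\Gamma$ is virtually abelian, and $D+1$ otherwise.*

The embedding comes from the next statement, applied with $\alpha$ close to $1$.

**Theorem 4.** *Let $G$ be a nonabelian simply connected nilpotent Lie group, with a left-invariant Riemannian distance $d$ and degree of growth $D$. If $0<\alpha<1$ and $N>D/\alpha$, there are a map $F:G\to\mathbb R^N$ and a constant $C$ such that, for $p,q\in G$,*
$$
C^{-1}\min\{d(p,q),d(p,q)^\alpha\}\le|F(p)-F(q)|\le C\min\{d(p,q),d(p,q)^\alpha\}. \tag{5}
$$

**Corollary 6.** *(a) Let $G$ be a nonabelian Carnot group, with Carnot–Carathéodory distance $d_c$ and Hausdorff dimension $D$. For $0<\alpha<1$, the space $(G,d_c^\alpha)$ has a bilipschitz embedding in $\mathbb R^N$ if and only if $N>D/\alpha$. The least $N$ such that $(G,d_c)$ embeds quasisymmetrically in $\mathbb R^N$ is $D+1$.*

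*(b) For $m\ge2$, the least dimension of a real hyperbolic space in which $\mathbb CH^m$, $\mathbb HH^m$, or $\mathbb OH^2$ embeds quasi-isometrically is $2m+2$, $4m+4$, or $24$, respectively.*

The problem of comparing the embedding dimension with the rate of growth goes back to a conjecture of Levin, and of Linial, London, and Rabinovich, on graphs; see Krauthgamer and Lee [KL]. Bernshteyn and Yu [BY] proved that graphs of polynomial growth embed coarsely in dimension $O(D)$. For snowflakes of doubling spaces, Naor and Neiman [NN] obtained a dimension proportional to the logarithm of the doubling constant, uniformly for $\alpha$ near $1$. David and Snipes [DS] gave a constructive proof of this uniformity. Tao [T] for the Heisenberg group, and Ryoo [R] for Carnot groups, obtained the optimal distortion in a large bounded dimension. Sharp dimensions appear in [A] for the line, and in [DT] for $\mathbb R^n$ with $\alpha$ close to $1$.

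To our knowledge, the least dimension was not known even for the first Heisenberg group, where $n=3$ and $D=4$. What is new here is the construction of the embeddings. The lower bounds are standard consequences of Pansu's work, and we include them for completeness. We make no attempt to control the constant in (5).

We take our main idea from [DS]. We work along a very sparse sequence of scales, and perturb the map by sums $\sum v_j\varphi_j$ of bump functions. The vectors $v_j$ are chosen successively, so as to pass a list of tests indexed by a net, and a good choice exists because each test rules out few candidates.

In [DS] there is enough room for this to separate all pairs of points. Here the codimension may be $2$, and a generic perturbation has double points. So we only ask that each small ball meet a bounded number of sheets, as Gromov and Guth [GG] do in their work on thick embeddings. They then separate the sheets by general position, which requires $N\geq 2n+1$. We stretch $G$ in one direction at a time instead. The sheets that come close to each other are then linearly ordered, and we can stack them in that order. Finally, Nash's spirals [N] keep the distortion from accumulating.

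&nbsp;

Let us set up the proof of Theorem 4. Fix $G$, $\alpha$, and $N$, and put $M=N-n$. By Remark 1, $M\ge2$. The assumption on $N$ says that $D-n\alpha<M\alpha$, so we can fix $\beta$ with
$$
1/M<\beta<1\quad\text{and}\quad \beta(D-n\alpha)<\alpha. \tag{7}
$$
Unless we say otherwise, the constants $C$ and $c$ in the three lemmas below depend only on $n$, $N$, and $\beta$.

A *frame* is a basis $E=(E_1,\dots,E_n)$ of $\mathfrak g$, seen as a list of left-invariant vector fields. It is orthonormal for a unique Riemannian metric, with distance $d_E$ and closed balls $B_E(p,r)$. We write $\nabla f$ and $\nabla^2f$ for the lists of the $E_if$ and of the $E_iE_jf$. When $f$ also depends on a variable $y\in\mathbb R^M$, we add the fields $\partial/\partial y_l$ to the frame.

Call $E$ *$\kappa$-flat* when all the brackets $[E_i,E_j]$ have length at most $\kappa$ in this metric. Consider the global coordinates $x\mapsto p\exp(\sum x_iE_i)$ centered at a point $p$. By the Campbell–Hausdorff formula, the coefficients of $E_i$ are polynomials in $x$ and the structure constants, and $E_i=\partial/\partial x_i$ when these constants vanish. So, given $R\geq10$, we can ensure the following by taking $\kappa$ small:

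- on $B_E(p,R)$, the $E_i$ are as close as we wish to the $\partial/\partial x_i$ in $C^2$ norm;
- on the same ball, the ratio of $d_E$ to the Euclidean distance is as close as we wish to $1$;
- for $|t|\le R$, the maps $\mathrm{Ad}(e^{tE_i})$ are as close as we wish to the identity.

We say that $E$ is *flat enough* when $\kappa$ is small enough for the uses of these facts in the argument at hand. The threshold may depend on all the parameters of that argument. This will cost nothing, because $\kappa$ is chosen last. In particular, for $0<r\le r'\le R$,
$$
\text{an $r$-separated set has at most $(5r'/r)^n$ points in a ball of radius $r'$.} \tag{8}
$$

Given a flat enough frame, choose a maximal $1$-separated set $\{x_j\}$ in $G$. Choose smooth functions $\varphi_j:G\to[0,1]$ such that
$$
\varphi_j=1\text{ on }B_E(x_j,1),\qquad \varphi_j=0\text{ outside }B_E(x_j,2),\qquad |\nabla\varphi_j|+|\nabla^2\varphi_j|\le C. \tag{9}
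$$
Set $C_0=50^n$. By (8), a greedy coloring splits the indices into $C_0$ colors, in such a way that points $x_j$ of the same color are more than $10$ apart.

The same construction at a scale $\delta<1$ gives a partition of unity. If we use it to interpolate the values of a bounded function $f$ on the net, we get a smooth function $f_\delta$. Each $f_\delta(p)$ is an average of values of $f$ on $B_E(p,2\delta)$, and
$$
|\nabla f_\delta|+|\nabla^2f_\delta|\le C\delta^{-2}\sup|f|. \tag{10}
$$

We shall embed $G$ together with a neighborhood. Let $\mathbb B$ be the open unit ball of $\mathbb R^M$, and let $U\subset G$ be open. An *$L$-tube over $U$ for the frame $E$* is a smooth injective map $\Phi:U\times\mathbb B\to\mathbb R^N$ such that the $N\times N$ matrix $\nabla\Phi$ is everywhere invertible, with
$$
\|\nabla\Phi\|\le L,\qquad\|(\nabla\Phi)^{-1}\|\le L,\qquad|\nabla^2\Phi|\le L. \tag{11}
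$$
Its *core* is $F=\Phi(\cdot,0)$. For $0<t\le1$, set $U_t=\{p\,;\,B_E(p,t)\subset U\}$. If $p\in U_t$ and $q\in U$, then
$$
|F(p)-F(q)|\le L\,d_E(p,q)\quad\text{when }d_E(p,q)\le t, \tag{12}
$$
and in all cases
$$
|F(p)-F(q)|\ge L^{-1}\min\{t,d_E(p,q)\}. \tag{13}
$$
To check (13), suppose that $|F(p)-F(q)|<t/L$. Lift the segment $[F(p),F(q)]$ by the local diffeomorphism $\Phi$, starting from $(p,0)$. The lift has length at most $L|F(p)-F(q)|<t$, so it stays in a compact subset of $U\times\mathbb B$ and exists to the end. Since $\Phi$ is injective, it ends at $(q,0)$, and (13) follows.

&nbsp;

We want to stretch a tube by a large factor $K$ in one direction, inside the old tube. By a comparison of volumes, the new tube cannot be thicker than $CK^{-1/M}$. We shall reach the thickness $\rho$, where
$$
\rho=K^{-\beta};\qquad\text{we also set}\qquad T=K\rho\le K. \tag{14}
$$

The following operator will be used twice. For a flat enough frame with first vector $Y$, and $0<a\le K$, set
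$$
I_af(p)=\int_0^a\Big(1-\frac ta\Big)f(pe^{-tY})\,dt.
$$
An integration by parts gives
$$
Y(I_af)(p)=f(p)-\frac1a\int_0^af(pe^{-tY})\,dt. \tag{15}
$$
The right translation by $e^{-tY}$ acts on left-invariant fields by $\mathrm{Ad}(e^{tY})$, which is close to the identity. So this translation is $2$-Lipschitz, and
$$
|\nabla^kI_af(p)|\le C\int_0^a|\nabla^kf(pe^{-tY})|\,dt\qquad\text{for }k=1,2. \tag{16}
$$

**Lemma 17.** *There is a constant $C_1$ with the following property. If $K$ is large enough, and $E$ is a flat enough frame with first vector $Y$, there is a smooth map $w:G\to\mathbb R^M$ such that*
$$
|w|\le1/100,\qquad|\nabla w|+|\nabla^2w|\le C_1, \tag{18}
$$
*and, for all $p\in G$ and $y\in\mathbb R^M$,*
$$
\big|\{t\in[0,T]\,;\ |w(pe^{-tY})-y|\le2\rho\}\big|\le C_1\rho. \tag{19}
$$

We first construct a bounded map whose derivative along $Y$ stays away from $0$. Let $\theta_0(p)\in[0,1]$ be the square of the distance from $p$ to the net $\{x_j\}$, and set $h=1/(2C_0)$.

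Fix $p$, and consider the $2C_0+1$ points $pe^{-tY}$ with $t\in h\mathbb Z\cap[0,1]$. Their nearest points in the net lie in $B_E(p,2)$. By (8), three of them, with parameters $t_1<t_2<t_3$, have the same nearest point $x_j$. In the coordinates centered at $p$, the squared Euclidean distance from $pe^{-tY}$ to $x_j$ is a monic quadratic polynomial in $t$. At $t_2$ it lies below its chord over $[t_1,t_3]$ by $(t_2-t_1)(t_3-t_2)\ge h^2$. Since $E$ is flat enough, $\theta_0$ oscillates by at least $h^2/2$ on these three points.

Smoothing $\theta_0$ as in (10), we get $\theta:G\to[0,1]$, with $|\nabla\theta|+|\nabla^2\theta|\le C$, which oscillates by at least $h^2/4$ on every segment $\{pe^{-tY};\,0\le t\le1\}$. Because $\theta$ is $C$-Lipschitz,
$$
1-\Big|\int_0^1e^{i\theta(pe^{-tY})}dt\Big|^2=\int_0^1\!\!\int_0^1\big[1-\cos\big(\theta(pe^{-tY})-\theta(pe^{-t'Y})\big)\big]\,dt\,dt'\ge c. \tag{20}
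$$
Set $w_0=\frac1{100}I_1(e^{i\theta})$, with values in $\mathbb C=\mathbb R^2\subset\mathbb R^M$. Then $|w_0|\le1/200$, and $|\nabla w_0|+|\nabla^2w_0|\le C$ by (16). By (15) and (20), $|Yw_0|\ge2c_1$ for some constant $c_1>0$.

We look for $w$ in the form
$$
w=w_0+\sum_jv_j\varphi_j,\qquad v_j\in B(0,\tau)\subset\mathbb R^M. \tag{21}
$$
We take the constant $\tau$ so small that, for every choice of the $v_j$, we have (18) and $|Yw|\ge c_1$.

Call $Z(p,y)$ the set in (19). Since $|Y^2w|\le C$, on each interval of length $c_1/(2C)$ the component of $w(pe^{-tY})$ along some unit vector has a derivative at least $c_1/2$. Hence $Z(p,y)$ meets each interval of length $20$ in a set of measure at most $C\rho$. It is therefore enough to arrange, for an integer $m$ that depends only on $n$, $N$, and $\beta$, that
$$
\text{no set $Z(p,y)$ contains $m$ points at mutual distances $\geq 10$.} \tag{22}
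$$

Next we discretize. A *test* is a pair $(p',y')$, where $p'$ belongs to a fixed maximal $\rho$-separated subset of $G$, and $y'$ to a fixed maximal $\rho$-separated subset of $\mathbb B$. The test *fails* if there are $t_1,\dots,t_m\in\rho\mathbb Z\cap[0,T]$, at mutual distances at least $9$, such that
$$
|w(p'e^{-t_aY})-y'|\le C_2\rho\qquad\text{for }1\le a\le m. \tag{23}
$$
Suppose that (22) is false for some $(p,y)$. Then $y\in\mathbb B$, and we can move $p$, $y$, and the $m$ parameters by at most $\rho$ to put them in these discrete sets. Since $w$ is $C$-Lipschitz and the right translations are $2$-Lipschitz, we obtain a test that fails, provided that the constant $C_2$ is large enough. So we just need to pass all the tests.

We measure sets of choices of the $v_j$ with the product of the normalized Lebesgue measures on $B(0,\tau)$. Fix a test and parameters $t_a$ as above. The points $p_a=p'e^{-t_aY}$ are at least $8$ apart. Pick $j_a$ such that $p_a\in B_E(x_{j_a},1)$. By (9), $w(p_a)$ is the sum of $v_{j_a}$ and of terms that involve none of $v_{j_1},\dots,v_{j_m}$. Thus (23) holds for a proportion at most $(C_2\rho/\tau)^{Mm}$ of the choices. There are at most $(K+1)^m$ lists of parameters, so the proportion of choices for which a given test fails is at most
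$$
(CK\rho^M)^m=(CK^{1-\beta M})^m. \tag{24}
$$

We now choose the vectors, in blocks. Let $\{z_l\}_{l\geq1}$ be a maximal $K$-separated set in $G$, and put each index $j$ in one block $l$ such that $d_E(x_j,z_l)\le K$. A test $(p',y')$ only involves blocks for which $d_E(z_l,p')\le3K$. By (8), each test involves at most $C_0$ blocks, and each block is involved in at most $C(K/\rho)^n\rho^{-M}\le K^{2N}$ tests.

Suppose that the vectors of the blocks $1,\dots,l-1$ have been chosen. Call *risk* of a test the proportion of the choices of the remaining vectors for which it fails. The present risk is the average, over the choices for the block $l$, of the next one. By Markov's inequality, the choices for which the next risk exceeds $2K^{2N}$ times the present one form a proportion at most $(2K^{2N})^{-1}$. At most $K^{2N}$ tests are concerned, so we can choose the vectors of the block $l$ so that this happens for no test. The risks of the other tests do not change.

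Once all the blocks involved in a test are chosen, its risk is $0$ or $1$. By (24), it is also at most
$$
(2K^{2N})^{C_0}(CK^{1-\beta M})^m.
$$
Recall that $\beta M>1$, and fix $m>2NC_0/(\beta M-1)$. For $K$ large this bound is less than $1$, so no test fails. This proves (22), and Lemma 17. □

The graph of $w$ may come very close to itself. But (19) says that few sheets do so at any given place, and this leaves room to stack them.

**Lemma 25.** *There is a constant $C_3\geq1$ with the following property. Let $K$ be large enough, let $E$ be flat enough, and let $F$ be the core of an $L$-tube over $U$ for $E$. Then there is a $C_3L$-tube over $U_1$ for the frame*
$$
E'=\rho\,(E_1/K,E_2,\dots,E_n) \tag{26}
$$
*whose core $F'$ satisfies $|\rho F'-F|\le L/50$.*

If $E$ is $\kappa$-flat, then $\widetilde E=(E_1/K,E_2,\dots,E_n)$ is $K\kappa$-flat. So we can apply Lemma 17 to $\widetilde E$, whose first vector is $Y=E_1/K$, and get a map $w$.

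Let $\chi:\mathbb R^M\to[0,1]$ be smooth, equal to $1$ on $\mathbb B$, and supported in $2\mathbb B$. On $G\times\mathbb R^M$, set
$$
f(p,y)=\chi\Big(\frac{w(p)-y}\rho\Big)\qquad\text{and}\qquad u(\cdot,y)=\frac1{2C_1}\,I_T\big(f(\cdot,y)\big). \tag{27}
$$
By (19), $0\le u\le\rho/2$. By (15), (19), and the relation $T=K\rho$,
$$
1+E_1u=1+K\,Yu\ge\frac12+\frac K{2C_1}f. \tag{28}
$$
In the frame $(E',\rho\,\partial_y)$, the first and second derivatives of $f$ are bounded by $C$, by (18). They vanish unless $|w(p)-y|\le2\rho$. Then (16), which also holds for derivatives in $y$, and (19) show that
$$
\text{the first and second derivatives of $u/\rho$ in the frame $(E',\rho\,\partial_y)$ are at most $C$.} \tag{29}
$$

Define
$$
S_1(p,y)=(p,\,w(p)+\rho y)\qquad\text{and}\qquad S_2(p,y)=(pe^{u(p,y)E_1},\,y).
$$
The map $S_1$ is clearly injective. The map $S_2$ preserves each line $pe^{\mathbb RE_1}\times\{y\}$, and by (28) it is increasing on that line, so it is injective too. Moreover $S_2\circ S_1$ sends $U_1\times\mathbb B$ into $U\times\mathbb B$. If $\Phi$ is the given tube, we therefore get an injective map
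$$
\Phi'=\rho^{-1}\,\Phi\circ S_2\circ S_1:U_1\times\mathbb B\to\mathbb R^N. \tag{30}
$$
Its core satisfies $|\rho F'-F|\le L(\rho/2+1/100)\le L/50$.

It remains to check (11). From the frame $(E',\partial_y)$ to the frame $(E',\rho\,\partial_y)$, the derivative of $S_1$ has the matrix
$$
J_1=\begin{pmatrix}I&0\\ (\widetilde E_iw)_i&I\end{pmatrix}.
$$
The derivative of $S_2$ sends $(V,\eta)\in\mathfrak g\times\mathbb R^M$ to
$$
\big(\mathrm{Ad}(e^{-uE_1})[\,V+du(V,\eta)E_1\,],\ \eta\big).
$$
So, from the frame $(E',\rho\,\partial_y)$ to the frame $(\rho E,\rho\,\partial_y)$, its matrix is $J_3J_2$. Here $J_3$ is the matrix of $\mathrm{Ad}(e^{-uE_1})\oplus I$, which is close to the identity. The matrix $J_2$ agrees with the identity except in its first row, and this row is the sum of $(K^{-1},0,\dots,0)$ and the gradient of $u/\rho$ from (29). Its first entry is $K^{-1}+Yu$. By (28), this is at least $1/(2C_1)$ on $S_1(G\times\mathbb B)$, where $f=1$.

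Thus, at the points that concern us, $J_1$, $J_2$, and $J_3$ are bounded by $C$, and so are their inverses and their first derivatives. Since
$$
\nabla\Phi'=(\nabla\Phi)\,J_3J_2J_1,
$$
with each factor evaluated at the appropriate point, $\Phi'$ is a $C_3L$-tube for $E'$. □

It matters that $C_3$ does not depend on $K$. The next lemma brings the constant of a tube back to $2$, at a price that depends only on that constant. It is a uniform version of one stage of Nash's construction [N].

**Lemma 31.** *For each $L\ge2$ there is $\sigma_0\in(0,1)$ with the following property. Let $E$ be flat enough, let $F$ be the core of an $L$-tube over $U$ for $E$, and let $0<\sigma\le\sigma_0$. Then there is a $2$-tube over $U_1$ for the frame $\sigma E/(2L)$ whose core $F'$ satisfies $|\sigma F'-F|\le1$.*

Set $t=1/(nC_0+1)$. We first explain how to make a tube nearly orthogonal to its core. Let $H$ be the core of a $\Lambda$-tube $\Phi$ over an open set $W$, for the frame $E$, and let $0<\varepsilon\le1/20$. Until the end of the next paragraph, constants may depend on $\Lambda$ and $\varepsilon$.

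Apply the Gram–Schmidt process to the columns of $\nabla\Phi(p,0)$, and keep the last $M$ vectors. Their gradients are bounded, by (11). Smooth them as in (10), at a small enough scale. We get a field $\nu$ of $N\times M$ matrices on $W_{t/2}$, with two bounded derivatives, such that $\nu(p)$ is within $\varepsilon$ of an isometry from $\mathbb R^M$ onto the normal space of $H$ at $p$. Set
$$
\Psi(p,y)=H(p)+\nu(p)y. \tag{32}
$$
The matrix $\nabla\Psi(p,0)=(\nabla H,\nu)$ has a bounded inverse, and $\nabla^2\Psi$ is bounded for $|y|\leq 1$. By the inverse function theorem, there is a uniform $r_1>0$ such that, for $p\in W_t$, the map $\Psi$ is injective on $B_E(p,r_1)\times r_1\mathbb B$, and $(\nabla\Psi)^{-1}$ is bounded there. Now suppose that $\Psi(p,y)=\Psi(q,y')$, with $p,q\in W_t$ and $|y|,|y'|<r$. Then $|H(p)-H(q)|\le4r$, and (13) gives $d_E(p,q)\le r_1$ if $r$ is small enough. So $\Psi$ is injective on $W_t\times r\mathbb B$, for some $r=r(\Lambda,\varepsilon)\in(0,r_1)$.

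Next let $\phi_{j,1},\dots,\phi_{j,n}$ be the coordinates centered at $x_j$, and set $a_j=\varphi_j/(\sum_l\varphi_l^2)^{1/2}$. Since $E$ is flat enough, every tangent vector $V$ satisfies
$$
0.9\,|V|^2\le\sum_j\sum_ia_j^2\,d\phi_{j,i}(V)^2\le1.1\,|V|^2. \tag{33}
$$
Fix a color $\xi$ and an index $i$. For a large number $\omega$, set
$$
z=2L\sum_{j\text{ of color }\xi}a_j\,(\cos\omega\phi_{j,i},\ \sin\omega\phi_{j,i},\ 0,\dots,0)\qquad\text{and}\qquad\widehat H=H+\omega^{-1}\nu z.
$$
The terms of the sum have disjoint supports, so $|z|\le2L$. If $\omega>4L/r$, then $\widehat H$ is the core of
$$
(p,y)\mapsto\Psi\big(p,\ \omega^{-1}z(p)+ry/2\big).
$$
This is a $\widehat\Lambda$-tube over $W_t$, where $\widehat\Lambda$ depends only on $\Lambda$, $\varepsilon$, $\omega$, and $L$.

On the support of $a_j$, for $j$ of color $\xi$, we have
$$
d\widehat H=dH+2La_j\,(\nu\zeta)\,d\phi_{j,i}+O(\omega^{-1}),
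$$
where $\zeta$ is a unit vector of $\mathbb R^M$. The vector $\nu\zeta$ is within $\varepsilon$ of a unit normal vector. Choose $\varepsilon$ small and then $\omega$ large, depending only on $\Lambda$ and $L$. We get that $|\widehat H-H|\le t$ and
$$
\Big|\,|d\widehat H(V)|^2-|dH(V)|^2-4L^2\sum_{j\text{ of color }\xi}a_j^2\,d\phi_{j,i}(V)^2\Big|\le t\,|V|^2. \tag{34}
$$

Start from $H=F$, and do this once for each of the $nC_0$ pairs $(\xi,i)$. We obtain the core $F^*$ of a tube over $U_{1-t}$, whose constant depends only on $L$, and $|F^*-F|\le1$. By (33), (34), and the bounds $|dF(V)|\le L|V|$ and $L\ge2$,
$$
0.9\,|V|\le(2L)^{-1}|dF^*(V)|\le1.2\,|V|. \tag{35}
$$

Apply (32) once more, with $H=F^*$ and $\varepsilon=1/20$. For $\sigma\le r$, the map $\Phi'(p,y)=\sigma^{-1}\Psi(p,\sigma y)$ is injective on $U_1\times\mathbb B$. In the frame $\sigma E/(2L)$,
$$
\nabla\Phi'=\big((2L)^{-1}\nabla F^*,\ \nu\big)+O(\sigma)\qquad\text{and}\qquad\nabla^2\Phi'=O(\sigma),
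$$
where $\nabla F^*$ is still computed in the frame $E$, and the constants depend only on $L$. By (35), the singular values of $\nabla\Phi'$ lie in $[1/2,2]$ when $\sigma$ is small. So $\Phi'$ is a $2$-tube, with core $F^*/\sigma$, and Lemma 31 is proved. □

&nbsp;

We can now choose the scales. Set $L=2C_3^n$, and for a large number $\lambda$ put
$$
K_i=\frac{\lambda^{s_i-\alpha}}{2L},\qquad\rho_i=K_i^{-\beta},\qquad\sigma=\frac{\lambda^{-\alpha}}{\rho_1\cdots\rho_n}. \tag{36}
$$
When $\lambda\to+\infty$, each $K_i$ tends to $+\infty$, because $\alpha<1\le s_i$. Also $\sigma\le\lambda^{\beta(D-n\alpha)-\alpha}$ tends to $0$, by (7). We fix $\lambda$ so large that Lemma 25 applies to every $K_i$, and
$$
\sigma\le\sigma_0(L),\qquad\lambda^\alpha\ge2,\qquad(nL+1)\max_i\rho_i\le1/100.
$$

Let $F$ be the core of a $2$-tube for a flat enough frame $E$. Apply Lemma 25 $n$ times; at the $i$-th step, use $K=K_i$ and let the $i$-th vector of the frame play the role of the first. This gives an $L$-tube, to which we apply Lemma 31. The result is a $2$-tube for the frame whose $i$-th vector is
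$$
\frac\sigma{2L}\,\frac{\rho_1\cdots\rho_n}{K_i}\,E_i=\lambda^{-s_i}E_i, \tag{37}
$$
and its core $F'$ satisfies
$$
|\lambda^{-\alpha}F'-F|\le\frac2{50}+\rho_1(nL+1)\le\frac1{20}. \tag{38}
$$

We apply this to the frames
$$
E^k=(\kappa\lambda^{ks_1}X_1,\dots,\kappa\lambda^{ks_n}X_n),\qquad k\ge0, \tag{39}
$$
so that (37) leads from $E^k$ to $E^{k-1}$. The bracket $[X_i,X_j]$ only involves vectors $X_l$ with $s_l\ge s_i+s_j$, so the frames $E^k$ are $C\kappa$-flat, with $C$ depending only on the basis $X_i$. The intermediate frames come from the $E^k$ by finitely many fixed diagonal changes. Hence we can fix $\kappa>0$ so small that all of these frames are flat enough. Write $d_k$ and $B_k$ for the distance and the balls of $E^k$.

We first embed a large ball. Fix $k_0\geq1$, and let $x(p)$ denote the coordinates centered at the identity $e$, for the frame $E^{k_0}$. The map $(p,y)\mapsto(x(p),y)$ is a $2$-tube over the interior of $B_{k_0}(e,10)$. Starting from it, we get $2$-tubes for $E^{k_0-1},\dots,E^0$.

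Each use of Lemma 25 or 31 removes from the domain a collar of width $1$ for the current distance, and multiplies that distance by at least $2$. So all our tubes are defined over $B_{k_0}(e,7)$. Denote by $\lambda^{-k\alpha}F_k$ the core of the tube for $E^k$. By (38), $|F_{k-1}-F_k|\le\lambda^{k\alpha}/20$, and so
$$
|F_0-F_k|\le\lambda^{k\alpha}/10\qquad\text{for }0\le k\le k_0. \tag{40}
$$

We claim that $F_0$ satisfies (5) on $B_{k_0}(e,1/3)$, with a constant that does not depend on $k_0$. Let $p$ and $q$ lie in this ball. If $d_0(p,q)<1$, the claim follows from (12) and (13), because $d_0$ is comparable to $d$.

Otherwise, let $k$ be the largest integer such that $d_k(p,q)\ge1$; note that $k<k_0$. We use (13) for $F_k$ and (12) for $F_{k+1}$. With (40), this yields
$$
\tfrac3{10}\,\lambda^{k\alpha}\le|F_0(p)-F_0(q)|\le3\lambda^{(k+1)\alpha}. \tag{41}
$$
Write $p^{-1}q=\exp\sum t_iX_i$. Since $d_{k+1}(p,q)<1$, flatness gives $|t_i|\le2\kappa\lambda^{(k+1)s_i}$ for all $i$. Since $d_k(p,q)\ge1$, we have $|t_i|\ge\kappa\lambda^{ks_i}/n$ for some $i$. Thus $\|p^{-1}q\|$ is comparable to $\lambda^k$. So is $d(p,q)$, by (2) and because $d_0(p,q)\geq 1$. Now (41) gives the claim.

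Finally we let $k_0$ tend to $+\infty$. The balls $B_{k_0}(e,1/3)$ exhaust $G$, and the corresponding maps $F_0-F_0(e)$ are uniformly Lipschitz. By Ascoli's theorem a subsequence converges, and its limit satisfies (5) on $G$. Theorem 4 is proved.

&nbsp;

We turn to Theorem 3. If $f:\Gamma\to\mathbb R^N$ is a coarse embedding, the preimages of unit balls have bounded cardinality. Hence, for $r\ge1$,
$$
\text{the $1$-neighborhood of $f(B(e,r))$ has measure at least $c\,r^D$.} \tag{42}
$$
Since $f$ is Lipschitz, this forces $N\ge D$. A virtually abelian group is quasi-isometric to $\mathbb R^D$, so this case is settled.

Now suppose that $\Gamma$ is not virtually abelian. It is quasi-isometric to the group $G$ of Remark 1, and Theorem 4, with $D/(D+1)<\alpha<1$, gives a coarse embedding in $\mathbb R^{D+1}$.

Assume that there is also a coarse embedding $f$ in $\mathbb R^D$, with $f(e)=0$. We may suppose that $\Gamma$ is a lattice in $G$. By [P1], the spaces $(\Gamma,d/r)$ converge, in the pointed Gromov–Hausdorff sense, to a Carnot group $G_\infty$ of Hausdorff dimension $D$. Its abelianization has dimension $\dim(\mathfrak g/\mathfrak g_2)<D$. Along a subsequence, the maps $f/r$ converge to a Lipschitz map $f_\infty:G_\infty\to\mathbb R^D$. Let $A$ be the image of the closed unit ball. By (42), every neighborhood of the compact set $A$ has measure at least $c$, so $|A|\ge c$.

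On the other hand, by [P2], $f_\infty$ has at almost every point $p$ a differential which is a group homomorphism. This differential factors through the abelianization, so it is not onto, and $|f_\infty(B(p,r))|=o(r^D)$ as $r\to0$. The Haar measure of $B(p,r)$ is proportional to $r^D$, so Vitali's covering lemma shows that the set of these points has a null image. The remaining points have zero $D$-dimensional Hausdorff measure, and their image is null too. Thus $|A|=0$. This contradiction proves Theorem 3.

&nbsp;

We end with Corollary 6. Let $G$ be a nonabelian Carnot group, with dilations $\delta_r$, and take the $X_i$ in the layers of $\mathfrak g$. Then $d_c(p,q)$ is comparable to $\|p^{-1}q\|$. Let $N>D/\alpha$, and let $F$ be as in Theorem 4, with $F(e)=0$. By (2) and (5), the maps $r^{-\alpha}F\circ\delta_r$ satisfy uniform bilipschitz bounds for $d_c^\alpha$ on the pairs such that $d_c(p,q)\ge C/r$. Along a subsequence $r\to+\infty$ they converge on a countable dense set, and the limit extends to a bilipschitz embedding of $(G,d_c^\alpha)$. This embedding is quasisymmetric for $d_c$.

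For the lower bounds, we check that the image of a quasisymmetric embedding $f:G\to\mathbb R^N$, with $N>n$, is porous. If not, for each $k\geq2$ there is a ball $B(f(p_k),kr_k)$ in which $f(G)$ is $(r_k/k)$-dense. Since $f(G)$ is connected, we can pick $q_k$ with $|f(q_k)-f(p_k)|=r_k$. Set $t_k=d_c(p_k,q_k)$ and
$$
f_k(p)=r_k^{-1}\big(f(p_k\,\delta_{t_k}p)-f(p_k)\big).
$$
These maps are uniformly quasisymmetric and normalized at two points. So they are uniformly proper, and a subsequence converges locally uniformly to an embedding [H, Chapter 10]. The limit is onto $\mathbb R^N$, which is impossible because $N>n$.

A porous subset of $\mathbb R^N$ has Hausdorff dimension less than $N$. But $(G,d_c^\alpha)$ has dimension $D/\alpha$, and every quasisymmetric image of $(G,d_c)$ has dimension at least $D$ ([P3]; see also [MT]). As $D>n$, part (a) follows.

Each space in (b) has horospherical coordinates $(p,t)\in G\times(0,+\infty)$, where $G$ is a nonabelian Carnot group with $D=2m$, $4m+2$, or $22$. After a normalization, its distance differs by a bounded amount from
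$$
2\log\frac{d_c(p,p')+\max(t,t')}{\sqrt{tt'}}. \tag{43}
$$
The same is true of real hyperbolic space of dimension $N+1$, with $\mathbb R^N$ in place of $G$; see [BS] and [BuS]. Take a bilipschitz embedding $F$ of $(G,d_c^\alpha)$ in $\mathbb R^{D+1}$. The map $(p,t)\mapsto(F(p),t^\alpha)$ multiplies (43) by $\alpha$, up to a bounded error. It is therefore a quasi-isometric embedding in real hyperbolic space of dimension $D+2$.

Conversely, a quasi-isometric embedding in dimension $N+1$ induces a quasi-Möbius embedding of the boundaries [BuS]. After composition with an isometry, it preserves the point at infinity, and restricts to a quasisymmetric embedding of $G$ in $\mathbb R^N$. By (a), $N\ge D+1$, and Corollary 6 is proved.

&nbsp;
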